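\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\nr}{{\operatorname{nr}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\title{Class Field Towers with Four Ramified Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p \ge 7$ be a prime. We prove that a normal extension of $\Q$ of
$p$-power degree, for instance a cyclic field of degree $p$, has an
infinite $p$-class field tower as soon as four primes ramify. Three
primes do not suffice. For $p = 3$ the correct number is five; for
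$p = 5$ it is four or five, and we cannot decide which.
\end{abstract}

\maketitle

\section{A Brief History of Ramification Bounds}

Let $p$ be an odd prime. A $p$-extension is a normal extension whose
Galois group is a pro-$p$ group, and $r_p(K)$ is the $p$-rank of the
class group of $K$. How many primes must ramify in a $p$-extension
of $\Q$ to force its $p$-class field tower to be infinite? The first
result in this direction is older than the discovery of infinite
towers, and is due to Fr\"ohlich (see \cite{Fr}):

\begin{prop}\label{PFr}
A finite abelian $p$-extension of $\Q$ with class number prime to $p$
is ramified at no more than three primes.
\end{prop}

The theorem of Golod \& Shafarevich \cite{GS}, in the form given by
Vinberg \cite{Vi} and Gasch\"utz, combines with genus theory to give
the following (see also Brumer \cite{Br}):

\begin{prop}
A cyclic field of degree $p$ with at least $3+2\sqrt p$ ramified
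primes has an infinite $p$-class field tower.
\end{prop}

Furuta \cite{Fu} found a bound that is independent of $p$, namely
eight; for further work on these towers see Takeuchi \cite{Ta}.
Martinet \cite{Ma} raised the analogous question for quadratic fields
and $p = 2$, which we do not consider.

Let $t(p)$ be the least integer such that every cyclic field of degree
$p$ with at least $t(p)$ ramified primes has an infinite $p$-class field
tower. Proposition \ref{PFr} suggests the value $4$, and so does the
following consequence of the work of Shafarevich and Koch \cite{Ko}:

\begin{prop}
If $S$ consists of four primes $\ell \equiv 1 \bmod p$, then the maximal
$p$-extension of $\Q$ unramified outside $S$ is infinite.
\end{prop}

To get a class field tower, however, one has to bound the ramification
indices. This adds one relation of degree $p$ for each prime. With five
primes the Golod--Shafarevich polynomial is $1-5z+5z^2+5z^p$; for
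$p \ge 5$ it is negative at $z = 0.45$, so that $t(p) \le 5$. With four
primes it is
$$ (1-2z)^2 + 4z^p, $$
which is positive on $(0,1)$ for every $p$. Cutting a tower by further
relations, as in Hajir, Maire \& Ramakrishna \cite{HMR}, needs a
negative value to start from. As far as we know, the case of four primes
has remained undecided for every odd $p$. We settle it here for all
$p \ne 5$.

Our method also applies to imaginary quadratic fields $k$.
Koch \& Venkov \cite{KV} proved that the $p$-class field tower of $k$ is
infinite if $r_p(k) \ge 3$. The case $r_p(k) = 2$ is open in general
\cite{Mc}. Using work of Pink \cite{Pi}, Luo \cite{Lu} showed that the
tower is finite if $p > 3$ and both relations of its group have
independent initial forms of degree $3$. In the other direction,
Ahlqvist \& Carlson \cite{AC} proved

\begin{prop}\label{PAC}
If $r_p(k) = 2$, and if two different unramified cyclic extensions
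$L/k$ of degree $p$ satisfy $r_p(L) \ge 4$, then the $p$-class field
tower of $k$ is infinite.
\end{prop}

\section{The Main Results}

\begin{thm}\label{T1}
Let $K/\Q$ be a finite $p$-extension in which $t$ primes ramify. If
$t \ge 4$ and $p \ge 7$, or if $t \ge 5$, then the $p$-class field
tower of $K$ is infinite.
\end{thm}

In particular, for $p \ge 7$ Fr\"ohlich's bound in Proposition \ref{PFr}
holds for all finite $p$-extensions of $\Q$, abelian or not. For $p = 3$
it does not, as the top of the tower in part b) of the next theorem shows.

\begin{thm}\label{T2}
\begin{enumerate}
\item[a)] For every odd $p$, there are infinitely many cyclic fields of
degree $p$ with three ramified primes and finite $p$-class field tower.
\item[b)] There are infinitely many cyclic cubic fields with four
ramified primes and finite $3$-class field tower. Among them are all
those of conductor $30303 = 9 \cdot 7 \cdot 13 \cdot 37$.
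\end{enumerate}
\end{thm}

\begin{cor}
We have $t(3) = 5$, and $t(p) = 4$ for all $p \ge 7$.
\end{cor}

For $p = 5$ we only obtain $t(5) \in \{4,5\}$.

Theorem \ref{T1} rests on the fact that four lines in projective
$3$-space over $\F_p$ have a common transversal over $\F_{p^2}$. We
apply this to the lines defined by the four decomposition groups, and
give double weight to the variables spanning the transversal. The square
$(1-2z)^2$ is then replaced by $(1-2z)(1-2z^2)$. This product takes
negative values, which leaves room for the relations of degree $p$.

The proof gives a result for fields that need not be normal:

\begin{cor}\label{C2}
Let $p \ge 7$ and let $K$ be a number field. Suppose that there are four
primes $\ell \equiv 1 \bmod p$ such that all primes of $K$ above them
have ramification index divisible by $p$. Then the $p$-class field
tower of $K$ is infinite.
\end{cor}

A different choice of weights gives a companion to Proposition \ref{PAC}
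in which a single extension is enough:

\begin{thm}\label{T3}
Let $p \ge 13$, let $k$ be imaginary quadratic, and let $L/k$ be an
unramified cyclic extension of degree $p$. Let $K$ be a subfield of
degree $p$ of the dihedral field $L$. If $r_p(K) \ge 4$, then the
$p$-class field tower of $k$ is infinite.
\end{thm}

For comparison, the Golod--Shafarevich theorem applied to $L$ requires
$r_p(L) \ge 2+2\sqrt p$, and for $r_p(k) = 2$ the general bound of
B\"olling \cite{Bo} is $r_p(K) \le \frac{p-1}2$. We have no numerical
example for Theorem \ref{T3}.

\section{Preliminaries}

Let $S = \{\ell_1, \ldots, \ell_t\}$ be a set of primes, each of them
$\equiv 1 \bmod p$ or equal to $p$; no other prime can ramify in a
$p$-extension of $\Q$. Let $k_j$ be the cyclic field of degree $p$
ramified only at $\ell_j$. Choose a character $\chi_j \ne 0$ of
$\Gal(k_j/\Q)$ with values in $\F_p$, regard it as a Dirichlet
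character, and put $a_{ij} = \chi_j(\ell_i)$ for $i \ne j$.

We use the following theorem of Koch \cite[\S\,11.4]{Ko}.

\begin{prop}
The Galois group of the maximal $p$-extension of $\Q$ unramified outside
$S$ is the quotient of the free pro-$p$ group $F$ on $x_1, \ldots, x_t$
by the relations
$$ y_i x_i y_i^{-1} = x_i^{\ell_i} \qquad (\ell_i \ne p). $$
Here, for every $i$, the elements $x_i$ and $y_i \in F$ map to generators
of a decomposition group at $\ell_i$. The image of $x_i$ generates the
inertia group as a normal subgroup of the decomposition group, and
$y_i$ maps to a lift of Frobenius.
\end{prop}

Consider the quotient
\begin{equation}\label{EG}
 \Gamma_S = \la x_1, \ldots, x_t : x_i^p = [x_i,y_i] = 1
            \ \ (1 \le i \le t) \ra .
\end{equation}
Koch's relations follow from these. Hence $\Gamma_S = \Gal(M_S/\Q)$,
where $M_S$ is the largest $p$-extension unramified outside $S$ with
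abelian decomposition groups and inertia groups of order at most $p$.
Replacing $x_j$ by a power, we may assume $\chi_j(x_j) = 1$. Multiplying
$y_i$ by a power of $x_i$, we may then assume
\begin{equation}\label{EY}
 y_i \equiv \prod_{j \ne i} x_j^{a_{ij}} \bmod \Phi(F),
\end{equation}
where $\Phi$ denotes the Frattini subgroup.

\begin{lem}\label{LM}
Let $K/\Q$ be a finite $p$-extension ramified at every prime of $S$.
Then $KM_S/K$ is unramified. If $K$ is cyclic of degree $p$ and ramified
exactly at $S$, then $M_S$ is the union of the $p$-class field tower
of $K$.
\end{lem}

\begin{proof}
Let $\ell \in S$. Since $\Z_\ell^\times$ has a unique open subgroup of
index $p$, there is a unique extension $E/\Q_\ell^\nr$ of degree $p$ that
is abelian over $\Q_\ell$. It contains the localizations of $M_S$ at
$\ell$.

Let $K_v$ be a completion of $K$ above $\ell$. Its maximal abelian
subextension over $\Q_\ell$ is ramified: otherwise that subextension
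would be cyclic, and by Burnside's basis theorem it would equal $K_v$.
Thus $K_v \Q_\ell^\nr \supseteq E$. Since $M_S$ is totally real, the first
claim follows.

If $K$ is cyclic of degree $p$, the union of its tower is a $p$-extension
of $\Q$ with inertia groups of order $p$ at the primes in $S$. A normal
subgroup of order $p$ in a pro-$p$ group is central, so the decomposition
groups are abelian. The tower is therefore contained in $M_S$, and the
first claim gives equality.
\end{proof}

\section{Weights}

Let $\F$ be a finite field of characteristic $p$. The completed group
ring $A = \F[[F]]$ is the ring of noncommutative power series in the
$X_i = x_i-1$. Let $V$ be the $\F$-span of the $X_i$. Choose any basis
$Z_1, \ldots, Z_t$ of $V$, and give $Z_h$ an integral weight $d_h \ge 1$.
Let $A_n$ be the ideal of series all of whose monomials in the $Z_h$ have
weight $\ge n$, and let $v(a)$ be the largest $n$ with $a \in A_n$.

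The next result is the weighted Golod--Shafarevich inequality; see
Vinberg \cite{Vi} and Ershov's survey \cite{Er}. We include the standard
proof because we have to refine it. An extension of scalars prior to the
choice of variables also occurs in Vogel's criterion for
mildness \cite{Vo}.

\begin{prop}\label{PV}
Let $J$ be the closed two-sided ideal generated by
$\rho_1, \ldots, \rho_s$, where $v(\rho_j) \ge n_j \ge 1$. If $B = A/J$
has finite dimension, then
$$ 1 - \sum_h z^{d_h} + \sum_j z^{n_j} > 0 \qquad (0 < z < 1). $$
\end{prop}

\begin{proof}
Let $B_n$ be the image of $A_n$, with $B_n = B$ for $n \le 0$. Put
$c_n = \dim B/B_n$ and $C(z) = \sum_{n \ge 1} c_n z^n$. Each $a \in A_1$
can be written uniquely as $\sum_h (D_h a) Z_h$. The map
$D = (D_1, \ldots, D_t)$ is left $A$-linear, and
$v(D_h a) \ge v(a) - d_h$. For $n \ge 1$ consider the surjection
$$ Q_n = \bigoplus_h B/B_{n-d_h} \longrightarrow B_1/B_n, \qquad
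   (b_h) \longmapsto \sum_h b_h Z_h. $$
Suppose that $\sum a_h Z_h \in J + A_n$. Since
$J = \sum_j A\rho_j + \sum_h JZ_h$, applying $D$ shows that the image of
$(a_h)$ in $Q_n$ lies in $N_n = \sum_j B \cdot D\rho_j \subseteq Q_n$.
Thus $N_n$ contains the kernel, and
\begin{equation}\label{EQ}
 c_n - \sum_h c_{n-d_h} + \dim N_n \ge 1.
\end{equation}
The image of $D\rho_j$ in $Q_n$ is killed by $B_{n-n_j}$, so it generates
a module of dimension at most $c_{n-n_j}$. Multiplying (\ref{EQ}) by
$z^n$ and summing, we find
$$ C(z)\Big(1 - \sum_h z^{d_h} + \sum_j z^{n_j}\Big) \ge \frac z{1-z}.
   \qedhere $$
\end{proof}

This would be enough to treat four primes for $p \ge 11$. For smaller $p$
we use the fact that a $p$-th power costs less than a general relation of
the same degree, a principle familiar from the theory of $p$-deficiency
\cite{SP}. Put $Y_i = y_i - 1$ and
$$ \kappa_p(z) = \frac{z^p(1-z)}{1-z^p}
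   = \frac1{z^{-1} + z^{-2} + \ldots + z^{-p}}. $$

\begin{prop}\label{PW}
Assume that $\Gamma_S$ is finite, that all $d_h$ are $1$ or $2$, and that
$v(X_iY_i - Y_iX_i) \ge m \ge 2$ for all $i$. Then
$$ 1 - \sum_h z^{d_h} + tz^m + \sum_i \lambda_i(z) > 0
   \qquad (0 < z < 1), $$
where $\lambda_i(z) = (1-z^{m-1})\kappa_p(z)$ if $v(X_i) = 1$, and
$\lambda_i(z) = z^{2p}$ if $v(X_i) = 2$.
\end{prop}

\begin{proof}
We have $B = \F[\Gamma_S] = A/J$, where $J$ is generated by the elements
$X_i^p$ and $X_iY_i - Y_iX_i$. We estimate the contribution of each such
pair to $\sum_n z^n \dim N_n$. If $v(X_i) = 2$, it is at most
$(z^{2p} + z^m)C(z)$, as before. So assume that $v(X_i) = 1$, and write
$X = X_i$, $Y = Y_i$.

Let $\bar B = \bigoplus_n B_n/B_{n+1}$, and let $\xi \in B_1/B_2$ be the
class of $X$; then $\xi^p = 0$. We claim that $\bar B$ is a free right
module over $\F[\xi]/(\xi^p)$. Choose a linear form $\chi$ on $V$ that
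vanishes on the $Z_h$ of weight $2$ and has $\chi(X) = 1$. By (\ref{EG}),
$x_j \mapsto \chi(X_j)$ defines a homomorphism $\chi: \Gamma_S \to \F$,
and $\partial g = \chi(g)g$ defines a derivation of $B$. For $Z \in V$ we
have $\partial Z \equiv \chi(Z) \bmod B_1$. Hence
$\partial Z_h \in B_{d_h-1}$, and so $\partial B_n \subseteq B_{n-1}$.
Thus $\partial$ induces a derivation of $\bar B$ with $\partial\xi = 1$.

Suppose that $u \in \bar B$ satisfies $u\xi = 0$. If $u = b\xi^{j-1}$
with $1 \le j < p$, then differentiating $b\xi^j = 0$ gives
$ju = -(\partial b)\xi^j$. By induction, $u \in \bar B\xi^{p-1}$. All
Jordan blocks of right multiplication by $\xi$ therefore have size $p$,
which proves the claim.

Lifting a homogeneous basis of $\bar B/\bar B\xi$, we get a homogeneous
basis of this free module. The Hilbert series of $\bar B/\bar B\xi^j$ is
therefore that of $\bar B$ multiplied by $(1-z^j)/(1-z^p)$, and it
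follows that
\begin{equation}\label{EH}
 \sum_n z^n \dim B/(B_n + BX^j) \le \frac{1-z^j}{1-z^p}\, C(z)
 \qquad (1 \le j < p).
\end{equation}

Now let $f$ and $g$ be the images in $Q_n$ of $D(X^p) = X^{p-1}DX$ and
$D(XY-YX) = X\,DY - Y\,DX$. In $B$ we have $X^p = 0$ and $XY = YX$, so
$Xf = 0$ and $X^{p-1}g = -Yf$. Consequently
$$ \dim (Bf + Bg) \le \dim B/(B_{n-p} + BX)
                    + \dim B/(B_{n-m} + BX^{p-1}). $$
By (\ref{EH}), the contribution of our pair is at most $C(z)$ times
$$ z^p\,\frac{1-z}{1-z^p} + z^m\,\frac{1-z^{p-1}}{1-z^p}
   = z^m + (1-z^{m-1})\kappa_p(z). $$
The proposition now follows from (\ref{EQ}).
\end{proof}

\section{The Upper Bound for $t(p)$}

\begin{prop}\label{PI}
The group $\Gamma_S$ is infinite if $t = 4$ and $p \ge 7$, and also if
$t = 5$.
\end{prop}

\begin{proof}
Let $t = 4$ and $p \ge 7$, and take $\F = \F_{p^2}$. By (\ref{EY}), the
linear part of $Y_i$ is $Y_i' = \sum_{j \ne i} a_{ij}X_j$. The alternating
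forms on $V$ defined over $\F_p$ make up a space of dimension $6$. Those
with
$$ \omega(X_i,Y_i') = 0 \qquad (1 \le i \le 4) $$
therefore contain a plane. The Pfaffian is a binary quadratic form on this
plane, so it has a nontrivial zero $\omega$ over $\F_{p^2}$. The form
$\omega$ has rank $2$.

Choose the basis of $V$ so that $Z_3$, $Z_4$ span the radical of $\omega$
and $\omega(Z_1,Z_2) = 1$. Put $d_1 = d_2 = 1$ and $d_3 = d_4 = 2$. Modulo
$A_2$ we have $X_i \equiv \alpha Z_1 + \beta Z_2$ and
$Y_i \equiv Y_i' \equiv \gamma Z_1 + \delta Z_2$, where
$\alpha\delta - \beta\gamma = \omega(X_i,Y_i') = 0$. Hence
$$ X_iY_i - Y_iX_i \equiv (\alpha\delta - \beta\gamma)(Z_1Z_2 - Z_2Z_1)
   = 0 \bmod A_3. $$
If $\Gamma_S$ were finite, Proposition \ref{PW} with $m = 3$ would give
\begin{equation}\label{EP}
 (1-2z)(1-2z^2) + \sum_{i=1}^4 \lambda_i(z) > 0.
\end{equation}
Take $z = \frac35$. The first term equals $-\frac7{125}$. Since
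$\sum_{j=1}^7 (\frac53)^j > 86$, we have $\kappa_p(z) < \frac1{80}$, and
clearly $z^{2p} < \frac1{80}$ as well. The left side of (\ref{EP}) is thus
less than $-\frac7{125} + \frac1{20} < 0$, a contradiction.

For $t = 5$ take $Z_h = X_h$, $d_h = 1$, $m = 2$ and $z = \frac25$. Then
$\kappa_p(z) \le \kappa_3(z) = \frac8{195}$, and
$$ 1 - 5z + 5z^2 + 5(1-z)\kappa_p(z) \le -\tfrac15 + \tfrac8{65} < 0.
   \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} and Corollary \ref{C2}]
Let $S$ consist of four, respectively five, of the ramified primes. By
Proposition \ref{PI}, $KM_S/K$ is an infinite $p$-extension. It is
unramified by Lemma \ref{LM} in the case of the theorem, and by
Abhyankar's lemma in the case of the corollary.
\end{proof}

For $p = 5$ and $v(X_1) = \ldots = v(X_4) = 1$, inequality (\ref{EP}) holds
on the whole interval $(0,1)$. This is why $t(5)$ remains undetermined.

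\section{The Lower Bound for $t(p)$}

By Lemma \ref{LM}, we have to find sets $S$ for which $\Gamma = \Gamma_S$
is finite. Let $\Gamma = \gamma_1 \supseteq \gamma_2 \supseteq \ldots$ be
the lower central series. Since $\Gamma/\gamma_2$ is elementary abelian,
so are all $\fg_n = \gamma_n/\gamma_{n+1}$. Thus $\fg = \bigoplus \fg_n$
is a Lie algebra over $\F_p$, generated by the basis
$\xi_1, \ldots, \xi_t$ of $\fg_1$ given by the $x_i$. It satisfies
$$ [\xi_i,\eta_i] = 0, \qquad \text{where} \quad
   \eta_i = \sum_{j \ne i} a_{ij}\xi_j. $$
If $\fg_n = 0$ for some $n$, then $\gamma_n = 1$ and $\Gamma$ is finite.

\subsection{Three Primes}

The argument here is Fr\"ohlich's \cite{Fr}. Choose primes
$\ell_1, \ell_2, \ell_3 \equiv 1 \bmod p$, in this order, such that
$$ a_{12} \ne 0, \qquad a_{13} = a_{32} = 0, \qquad
   a_{23} \ne 0, \qquad a_{31} \ne 0. $$
The conditions on $\ell_3$ concern its decomposition in the extensions of
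$\Q(\zeta_p)$ generated by $\sqrt[p]{\ell_1}$, $\sqrt[p]{\ell_2}$, $k_1$
and $k_2$. These are independent: in the compositum of the first two, only
the subfields of $\Q(\zeta_p)$ are abelian over $\Q$. By Chebotarev's
theorem there are infinitely many choices.

The first and the third relation give
$[\xi_1,\xi_2] = [\xi_3,\xi_1] = 0$, and then the second gives
$[\xi_2,\xi_3] = 0$. Hence $\fg_2 = 0$, which proves Theorem \ref{T2}.a).

\subsection{Four Primes and $p = 3$}

\begin{lem}\label{LC}
For $p = 3$, cubing induces a linear map $\pi: \fg_2 \to \fg_4$, and
$\pi[\xi_i,\eta] = -(\ad \xi_i)^2[\xi_i,\eta]$ for all $\eta \in \fg_1$.
\end{lem}

\begin{proof}
Let $x = x_i$, $w \in \Gamma$ and $u = [w,x] = w^{-1}x^{-1}wx$. Then
$1 = [w,x^3] = u\,u^x u^{x^2}$. Modulo $\gamma_5$ the conjugates of $u$
commute, and $1+x+x^2 = 3 + 3(x-1) + (x-1)^2$. Therefore
\begin{equation}\label{EC}
 u^3\,[u,x]^3\,[[u,x],x] \equiv 1 \bmod \gamma_5.
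\end{equation}
Taking $w \in \gamma_2$, we find $u^3 \in \gamma_5$. These $u$, together
with $\gamma_4$, generate the abelian group $\gamma_3/\gamma_5$, which
therefore has exponent dividing $3$.

The group $\gamma_2/\gamma_5$ has class at most $2$, and its commutator
subgroup lies in $\gamma_4/\gamma_5$. Cubing is thus an endomorphism of
$\gamma_2/\gamma_5$, and it kills $\gamma_3/\gamma_5$. For arbitrary $w$,
(\ref{EC}) now reads $u^3 \equiv [[u,x],x]^{-1}$. As the elements $u$
generate $\gamma_2$ modulo $\gamma_3$, both claims follow.
\end{proof}

\begin{prop}\label{P3}
Let $p = 3$, and assume that
\begin{equation}\label{EA}
 (a_{ij}) = \begin{pmatrix} * & -1 & 1 & -1 \\ 1 & * & -1 & -1 \\
            -1 & 0 & * & -1 \\ 0 & 1 & 1 & * \end{pmatrix}.
\end{equation}
Then $\Gamma$ has class at most $3$ and order at most $3^{10}$.
\end{prop}

\begin{proof}
Extend scalars in $\fg$ and in Lemma \ref{LC} to $\F_9 = \F_3(\theta)$,
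where $\theta^2 = \theta + 1$. The conjugate of $\theta$ is
$\theta' = 1 - \theta$; we have $\theta\theta' = -1$ and
$\theta^2 + \theta'^2 = 0$.

For an alternating form $\omega$ on $\fg_1$ put
$\omega_{ij} = \omega(\xi_i,\xi_j)$. The solutions of the four equations
$\omega(\xi_i,\eta_i) = 0$ are
$$ \omega_{13} = \omega_{34} = -\omega_{24} = u, \qquad \omega_{12} = w,
   \qquad \omega_{14} = \omega_{23} = u - w, $$
with $u$ and $w$ arbitrary. Their Pfaffian is
$$ \omega_{12}\omega_{34} - \omega_{13}\omega_{24}
   + \omega_{14}\omega_{23} = w^2 - uw - u^2. $$
Let $\omega$ and $\omega'$ be the solutions with $(u,w) = (1,\theta)$ and
$(1,\theta')$. They have rank $2$; let $W$ and $W'$ be their radicals.
Since $\omega - \omega'$ is nondegenerate, we have $\fg_1 = W \oplus W'$.

The span of the $\xi_i \wedge \eta_i$ is the common kernel of $\omega$ and
$\omega'$ on $\bigwedge^2 \fg_1$, so it contains $W \wedge W'$. Hence
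$[W,W'] = 0$. Thus $\fg$ is the sum of the subalgebra $\fa$ generated by
$W'$ and of its conjugate, and these two subalgebras commute.

Let $b_i$ be the component of $\xi_i$ in $W'$. From
$\omega(b_i,b_j) = \omega_{ij}$ we see that $b_1, b_3$ is a basis of $W'$
and that
$$ b_2 = \theta' b_1 + \theta b_3, \qquad b_4 = -b_1 + \theta' b_3. $$
Put $b = [b_1,b_3]$, $P = \ad b_1$ and $Q = \ad b_3$. The component of
degree $4$ of $\fa$ is spanned by $P^2b$, $Q^2b$ and $e = PQb = QPb$.

For each $i$ there is an $\eta \in W'$ with $[\xi_i,\eta] = b$, and
$\ad \xi_i = \ad b_i$ on $\fa$. By Lemma \ref{LC}, all four elements
$(\ad b_i)^2 b$ are equal to $c = -\pi b$. For $i = 1, 3$ this says
$P^2b = Q^2b = c$. For $i = 2$ it gives
$$ c = (\theta'^2 + \theta^2)c + 2\theta\theta' e = e, $$
and then $i = 4$ gives
$$ c = (1 + \theta'^2)c - 2\theta' e = (1-\theta')^2 c = \theta^2 c. $$
Since $\theta^2 \ne 1$, we conclude that $c = e = 0$. So $\fa$ and its
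conjugate vanish in degree $4$, and $\fg_4 = 0$. Finally, $\fg_1$, $\fg_2$
and $\fg_3$ have dimensions at most $4$, $2$ and $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}.b)]
Let $(\ell_1,\ldots,\ell_4) = (3,7,13,37)$. The characters $\chi_j$ have
conductors $9$, $7$, $13$, $37$ and are even; normalize them by
$\chi_j(2) = 1$. The following congruences show that $(a_{ij})$ is the
matrix (\ref{EA}):
$$ \begin{array}{r|cccc}
      & \bmod\ 9 & \bmod\ 7 & \bmod\ 13 & \bmod\ 37 \\ \hline
   3  &      & -2^2 & 2^4    & -2^8    \\
   7  & -2   &      & 2^{-1} & -2^{14} \\
   13 & 2^2  & -1   &        & 2^{11}  \\
   37 & 1    & 2    & -2     &
   \end{array} $$
Now replace $37$ by any prime with the same Frobenius class in the field
$\Q(\zeta_{819}, \sqrt[3]3, \sqrt[3]7, \sqrt[3]{13}\,)$. The last row of
the matrix does not change. Modulo the new prime, $3/7$ and $3/13$ are
cubes and $3$ is not, so after normalizing $\chi_4$ the last column does
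not change either. The theorem follows from Proposition \ref{P3} and
Lemma \ref{LM}.
\end{proof}

\section{Dihedral Extensions}

It remains to prove Theorem \ref{T3}. Let $G$ be the Galois group of the
$p$-class field tower of $k$. If $r_p(k) = 1$, then $G$ and $\Cl_p(L)$ are
cyclic, which contradicts $r_p(K) \ge 4$. If $r_p(k) \ge 3$, then $G$ is
infinite by \cite{KV}. We may therefore assume that $r_p(k) = 2$.

By Koch \& Venkov \cite{KV} (see also \cite{BBH}), $G$ has a minimal
presentation $F/R$ of the following kind. The group $F$ is free on $x$ and
$y$, the automorphism $\tau$ that inverts $x$ and $y$ induces complex
conjugation on $G$, and $R$ is generated as a normal subgroup by two
elements $r_1, r_2$ with $r_i^\tau = r_i^{-1}$. After possibly exchanging
$x$ and $y$, and replacing $x$ by a suitable $y^cxy^c$, we may assume that
$x$ fixes $L$. Then $y$ induces a generator $\sigma$ of $\Gal(L/k)$, and
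we may take $K$ to be the fixed field of $\tau$. Put $X = x-1$ and
$Y = y-1$ in $A = \F_p[[F]]$.

The next lemma uses the fact that each step in the
$(\sigma-1)$-filtration of $\Cl(L)$ changes the sign of $\tau$. See
Lemmermeyer \cite[\S\,4]{Le} for this shift of eigenspaces.

\begin{lem}\label{LD}
For $r \in R$ and $0 \le j \le 6$, the coefficient of $Y^jX$ in $r-1$
vanishes.
\end{lem}

\begin{proof}
The subgroup $H$ of $F$ fixing $L$ is free on $y^p$ and the $y^jxy^{-j}$
with $0 \le j < p$. Hence, in additive notation,
$$ M = H/\Phi(H) = \Omega x \oplus \F_p\, y^p, \qquad
   \Omega = \F_p[\la \sigma \ra] = \F_p[U]/(U^p), $$
where $U = \sigma - \sigma^{-1}$. The involution $\tau$ multiplies $y^p$ by
$-1$ and $U^jx$ by $(-1)^{j+1}$. If $\bar R$ is the image of $R$ in $M$,
then $M/\bar R \simeq \Cl(L)/p$. Since $(L:K) = 2$, the part of this group
fixed by $\tau$ has dimension $r_p(K)$.

Let $U^n\Omega x$ be the projection of $\bar R$ to $\Omega x$. Then
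$\bar R \supseteq U\bar R = U^{n+1}\Omega x$, so the fixed part is spanned
by the $U^jx$ with $j$ odd and $j \le n$. Thus $r_p(K) \ge 4$ implies
$n \ge 7$.

Define $F \to \GL_2(\F_p[T]/(T^7))$ by
$$ x \longmapsto \begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad
   y \longmapsto \begin{pmatrix} 1+T & 0 \\ 0 & 1 \end{pmatrix}. $$
On $H$ this homomorphism factors through $M$, and it kills $y^p$ and
$U^7\Omega x$. It is therefore trivial on $R$. For any $g \in F$, the
coefficient of $T^j$ in the upper right entry of the image of $g$ is the
coefficient of $Y^jX$ in $g-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Give $Y$ weight $1$ and $X$ weight $5$. For $1 \ne g \in F$, the part of
lowest weight of $g-1$ is primitive for the coproduct in which $X$ and $Y$
are primitive. It therefore lies in the free restricted Lie algebra on $X$
and $Y$ (Lazard \cite{La}). As $p \ge 13$, the elements of weight at most
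$11$ in this algebra are spanned by
$$ Y, \qquad (\ad Y)^jX \quad (0 \le j \le 6), \qquad [X,[X,Y]]. $$
By $R \subseteq \Phi(F)$ and Lemma \ref{LD}, we have $v(r_i-1) \ge 11$,
and the part of weight $11$ is a multiple of $[X,[X,Y]]$. After possibly
exchanging the $r_i$ and replacing $r_2$ by a suitable $r_1^cr_2r_1^c$,
which is again inverted by $\tau$, we have $v(r_2-1) \ge 12$.

Both weights are odd, so $\tau$ acts on $A_n/A_{n+1}$ as $(-1)^n$. Since
$r_2^\tau = r_2^{-1}$, this forces $v(r_2-1) \ge 13$. At $z = \frac56$ we
have
$$ 1 - z - z^5 + z^{11} + z^{13} < 0.1667 - 0.4018 + 0.1346 + 0.0935 < 0, $$
and $G$ is infinite by Proposition \ref{PV}.
\end{proof}

\section{Examples}

Each line of the table applies to all cyclic fields of degree $p$ with the
given conductor.
$$ \begin{array}{r|l|l}
  p & \text{conductor} & p\text{-class field tower} \\ \hline
  3 & 3^2 \cdot 7 \cdot 13 \cdot 37            & \text{finite} \\
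  3 & 3^2 \cdot 7 \cdot 13 \cdot 19 \cdot 37   & \text{infinite} \\
  5 & 5^2 \cdot 11 \cdot 31 \cdot 41 \cdot 61  & \text{infinite} \\
  7 & 7^2 \cdot 29 \cdot 43 \cdot 71           & \text{infinite} \\
 11 & 11^2 \cdot 23 \cdot 67 \cdot 89          & \text{infinite} \\
 13 & 13^2 \cdot 53 \cdot 79 \cdot 131         & \text{infinite}
 \end{array} $$
The eight fields in the first line have the same tower top. It is a
$3$-extension of $\Q$ of degree at most $3^{10}$, with four ramified primes
and class number prime to $3$. By Corollary \ref{C2}, the fields
$\Q(\sqrt[7]{m}\,)$ and $\Q(\zeta_m)$ with
$m = 29 \cdot 43 \cdot 71 \cdot 113$ have infinite $7$-class field towers.

\end{document}
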